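\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{ftheorem}{Theorem}
\renewcommand{\theftheorem}{\Alph{ftheorem}}
\theoremstyle{remark}
\newtheorem{fexample}[ftheorem]{Example}
\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\title{Schur algebras and KLR algebras of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\ge3$ and in every characteristic, we realize the monoidal category of polynomial representations of $\GL_N$ as a full subcategory, closed under subquotients, of the module category of the KLR algebras of finite type $\mathsf A_{4N-1}$. It follows that all decomposition numbers of Schur algebras and symmetric groups are decomposition numbers of KLR algebras of finite type $\mathsf A$. We also obtain prime simple modules with arbitrarily many self-extensions. This disproves the conjecture of Chari--Moura--Young on prime representations of quantum affine algebras.
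\end{abstract}

\section*{Introduction}

The KLR algebras $R_\beta$ of Khovanov--Lauda \cite{KL} and Rouquier \cite{R} categorify the positive half of a quantum group. Kato \cite{Kat} proved that in type $\mathsf{ADE}$ each PBW basis comes from a semi-orthogonal collection of $R_\beta$-modules. Brundan--Kleshchev--McNamara \cite{BKM} obtained this structure in all finite types and over all fields. Each of its strata is governed by a ring of symmetric polynomials, and the characters of the standard modules do not depend on the field.

This leaves the simple modules. In characteristic zero and type $\mathsf{ADE}$ they give the dual canonical basis \cite{VV}. Kleshchev--Ram \cite{KR} conjectured that their characters are the same in characteristic $p$, and Williamson \cite{Wi} found counterexamples. It is then natural to ask what kind of problem the determination of these characters is. In affine type, Kleshchev--Muth \cite{KM} found the Schur algebras inside the imaginary strata. In finite type there are no imaginary strata, so one could hope for an easier theory. We show that the Schur algebras are nevertheless present, together with their tensor product.

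To state this, fix $N\ge3$ and an algebraically closed field $\kk$. We consider the KLR algebras of type $\mathsf A_{4N-1}$ over $\kk$, with their induction product $\star$. In \S2 we single out a weight $\beta$ of height $4N^2$ and simple $R_\beta$-modules $H_0,\dots,H_N$ whose characters are independent of $\kk$. We put $E:=H_1$. Let $\mathcal C_m$ be the category of subquotients of finite direct sums of copies of $E^{\star m}$, and let $\mathcal C:=\bigoplus_{m\ge0}\mathcal C_m$.

\begin{ftheorem}[Schur--Weyl duality in finite type $=$ Theorem \ref{main}]\label{A}
There is a monoidal equivalence $\mathsf F$ from the category of polynomial representations of $\GL_N$ over $\kk$ to $\mathcal C$, with $\mathsf F(\kk^N)=E$. In particular, the image of $R_{m\beta}$ in $\mathrm{End}_\kk(E^{\star m})$ is Morita equivalent to the Schur algebra $S(N,m)$.
\end{ftheorem}

For a partition $\lambda$ with at most $N$ parts, let $\Delta(\lambda)$ and $L(\lambda)$ be the Weyl module and the simple module of $\GL_N$. By Theorem \ref{A}, the KLR module $\mathsf L_\kk(\lambda):=\mathsf F(L(\lambda))$ is simple.

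\begin{ftheorem}[Decomposition numbers $=$ Corollary \ref{dec}]\label{B}
The multiplicity of $\mathsf L_\kk(\mu)$ in a modular reduction of $\mathsf L_\CC(\lambda)$ is $[\Delta(\lambda):L(\mu)]$, and no other simple module occurs. Hence every decomposition matrix of a Schur algebra or a symmetric group is a submatrix of the decomposition matrix of a KLR algebra of finite type $\mathsf A$ in the same characteristic.
\end{ftheorem}

Thus a description of the simple modules in finite type $\mathsf A$ would contain the irreducible characters of all symmetric groups in all characteristics. It also follows that the conjecture of \cite{KR} fails for every prime in the single type $\mathsf A_{11}$.

The construction has a homological consequence in characteristic zero. A simple module is called prime if it is not a product of two non-trivial modules. Chari--Moura--Young \cite{CMY} conjectured that a non-trivial finite-dimensional simple module $X$ of a quantum affine algebra is prime if and only if $\dim\Ext^1(X,X)=1$. They proved this for $\mathfrak{sl}_2$.

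\begin{ftheorem}[Self-extensions $=$ Theorem \ref{ext} and Corollary \ref{CMY}]\label{C}
In characteristic zero, there is a prime simple KLR module $X$ of type $\mathsf A_{4N-1}$ with $\dim\Ext^1(X,X)\ge N-1$. The same holds for $U_q(\widehat{\mathfrak{sl}}_{4N})$ with $q$ generic. In particular, the conjecture of \cite{CMY} is false.
\end{ftheorem}

\begin{fexample}[$N=3$]
Let $h_k$ be the character of $H_k$. The module $H_1\star H_2$ has one simple factor $X$ other than $H_0\star H_3$, and $X$ corresponds to the simple module $L(2,1)$ of $\GL_3$. Its character is $h_1h_2-h_0h_3$ if $\mathrm{char}\,\kk\neq3$, and $h_1h_2-2h_0h_3$ if $\mathrm{char}\,\kk=3$. In characteristic zero $X$ is prime. It is a direct summand of $H_1\star H_2$, and it inherits one self-extension from each factor.
\end{fexample}

The analogue of $E$ for $N=2$ is a form of Leclerc's imaginary vector \cite{Le}, and the torsion example of type $\mathsf A_5$ in \cite{Wi} comes from its square. McNamara \cite{Mc} uses generalizations of the underlying singularity to produce torsion at all primes. The characters $h_k$ are classical: they are the Temperley--Lieb immanants of \cite{RS} in a product of two complementary minors. Letting symmetric groups act through $R$-matrices is the idea of \cite{KM} in affine type. We rely on the theory of $R$-matrices of Kang--Kashiwara--Kim--Oh \cite{KKK,KKKO1,KKKO2}. The Tannakian step is due to Bezrukavnikov \cite{Be}, and the use of Steinberg modules to extend functors is taken from \cite{CEH}. For recent work on products of simple modules in characteristic zero, see \cite{LM,Dr}.

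Section 1 recalls the facts on KLR algebras that we need. Section 2 constructs the modules $H_k$ from the invariants of four subspaces. Section 3 shows that $R$-matrices make $\mathcal C$ symmetric monoidal, and computes the exterior powers of $E$ by a deformation argument. Section 4 proves Theorems \ref{A} and \ref{B}, and Section 5 proves Theorem \ref{C}.

\begin{flushleft}{\small\bf Convention}\end{flushleft}

The field $\kk$ is algebraically closed and uncountable. The second assumption is harmless, since KLR algebras and Schur algebras are split over the prime field. Unless a parameter $z$ is present, modules are finite-dimensional and the polynomial generators $\kappa_a$ act nilpotently. Modules are ungraded unless we say otherwise, and $t$ denotes the grading shift. A simple factor is a composition factor. We write $e_k$ and $s_\lambda$ for the elementary symmetric polynomials and the Schur polynomials in $x_1,\dots,x_N$.

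\section{Recollection on KLR algebras}

Let $n:=4N$ and $I:=\{1,\dots,n-1\}$. The algebra $R_\beta$ of type $\mathsf A_{n-1}$ has generators $e(\mathbf m),\kappa_a,\tau_a$ as in \cite[\S2]{Kat}, and it is defined over $\ZZ$. A word of a module $M$ is a sequence $\mathbf m$ with $e(\mathbf m)M\neq0$. The words of $M\star M'$ are the shuffles of those of $M$ and $M'$.

Let $U\subset\GL_n(\CC)$ be the upper unitriangular group, with Lie algebra $\mathfrak n$ and simple root subgroups $u_i(s)$. The character $\chi_M\in\CC[U]$ is defined by
\[
\chi_M\bigl(u_{i_1}(s_1)\cdots u_{i_r}(s_r)\bigr)=\sum_{a_1,\dots,a_r\ge0}\dim e(i_1^{a_1}\cdots i_r^{a_r})M\ \prod_j\frac{s_j^{a_j}}{a_j!}.
\]
We speak of the words of any $f\in\CC[U]$ through its pairing with $U(\mathfrak n)$.

\begin{theorem}[\cite{KL} \S\S2--3]\label{KL}
Over any field, we have:
\begin{enumerate}
\item $\chi_{M\star M'}=\chi_M\chi_{M'}$, and the characters of the simple modules form a basis of $\CC[U]$. Characters take integer values on $U(\ZZ)$. Simple modules are gradable.
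\item Let $L$ be a simple $R_\beta$-module, and let $a$ be the largest number of letters $i$ at the end of a word of $L$. The restriction of $L$ to $R_{\beta-a\alpha_i}\boxtimes R_{a\alpha_i}$ is $L'\boxtimes L_{ai}$, where $L_{ai}$ is the simple $R_{a\alpha_i}$-module and $L'$ is simple with no word ending in $i$. The module $L$ is the head of $L'\star L_{ai}$. The mirror statement holds for initial letters.
\end{enumerate}
\end{theorem}

Let $J\subset I$. A $J$-tail of a word is a terminal segment whose letters lie in $J$. For $i\in J$, let $d_{J,i}(f)$ be the largest number of letters $i$ in a $J$-tail of a word of $f$.

\begin{lemma}\label{filt}
\begin{enumerate}
\item The weights of the $J$-tails of a simple module $L$ have a greatest element $\gamma_J(L)$. Its $\alpha_i$-coefficient is $d_{J,i}(\chi_L)$.
\item The space $\{f\mid d_{J,i}(f)\le r\}$ is spanned by simple characters. The same is true for initial segments.
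\item If $J=\{a,\dots,b-1\}$, then $d_{J,i}(f)$ is the degree of $f$ in $s$ when we add $s$ times generic combinations of the columns $a,\dots,i$ to the columns $i+1,\dots,b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a sequence $j_1,j_2,\dots$ in $J$ that contains each element infinitely often. We apply Theorem \ref{KL} 2) successively along it. This gives exponents $\mathbf a(L)=(a_1,a_2,\dots)$ and a simple module $L^J$ with no non-empty $J$-tail, and these data determine $L$. Put $\gamma_J(L):=\sum a_l\alpha_{j_l}$. Then $L$ is a quotient of $L^J\star M$ for some $R_{\gamma_J(L)}$-module $M$, which gives 1).

Let $f=\sum c_L\chi_L$. Among the $L$ with $c_L\ne0$, maximize first the $\alpha_i$-coefficient of $\gamma_J(L)$, then the height of $\gamma_J(L)$, and then $\mathbf a(L)$ lexicographically. Let $\mathbf a$ be the result. Delete the tail $\cdots j_2^{a_2}j_1^{a_1}$ from the words of $f$. This gives $\prod a_l!\cdot\sum_{\mathbf a(L)=\mathbf a}c_L\chi_{L^J}$, which is non-zero. Hence $d_{J,i}(f)=\max_{c_L\ne0}d_{J,i}(\chi_L)$, which is 2).

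Finally $U(\mathfrak n_J)=U(\mathfrak n_{J\setminus\{i\}})\,S(\mathfrak u)$, where $\mathfrak u$ is spanned by the root vectors of $\mathfrak n_J$ that involve $\alpha_i$. So $d_{J,i}(f)$ is the largest $r$ such that $S^r(\mathfrak u)$, acting from the right, does not kill $f$. This is 3).
\end{proof}

For an $R_\beta$-module $M$ whose $J$-tails have a greatest weight $\gamma$, let $M^{\rm top}$ be its restriction to $R_{\beta-\gamma}\boxtimes R_\gamma$. The Mackey filtration \cite[\S2.6]{KL} of such a restriction of a product has a single term. With componentwise induction on the right-hand side, this reads
\begin{equation}\label{top}
(M_1\star M_2)^{\rm top}\cong t^{-(\gamma_1,\beta_2-\gamma_2)}\,M_1^{\rm top}\star M_2^{\rm top}.
\end{equation}

Let $M_z$ be $M[z]$ with $\kappa_a$ acting as $\kappa_a+z$, where $\deg z=2$. By \cite[\S1.3]{KKK}, there are homomorphisms
\[
\mathsf R_{M,M'}(z_1-z_2):M_{z_1}\star M'_{z_2}\longrightarrow M'_{z_2}\star M_{z_1}.
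\]
They are defined over $\ZZ$, are natural in $M$ and $M'$, and satisfy the two hexagon identities. The composite $\mathsf R_{M',M}(-z)\mathsf R_{M,M'}(z)$ acts on the generating subspace $M\boxtimes M'$ by a product of factors $\pm(z+\kappa_a-\kappa_b)$, and the total sign depends only on the weights of $M$ and $M'$ \cite[Lemma 1.3.1]{KKK}. In particular, $\mathsf R(z)$ becomes invertible when $z$ is inverted.

Let $\mathbf r_{M,M'}$ be the lowest non-zero Taylor coefficient of $\mathsf R_{M,M'}(z)$. For simple modules, let $\Lambda(M,M')$ be its degree, and put $\dd(M,M'):=\frac12(\Lambda(M,M')+\Lambda(M',M))$. A simple module $M$ is real if $M\star M$ is simple.

\begin{theorem}[\cite{KKKO1} \S3, \cite{KKKO2} \S3.2 and \S4.1]\label{KKKO}
Let $L,M,X$ be simple modules.
\begin{enumerate}
\item We have $\dd(M,X)\ge0$. A simple factor $Y$ of $M\star X$ satisfies $\Lambda(L,Y)\le\Lambda(L,M)+\Lambda(L,X)$ and $\Lambda(Y,L)\le\Lambda(M,L)+\Lambda(X,L)$.
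\item $M$ is real if and only if $\mathbf r_{M,M}$ is a scalar.
\item Let $M$ be real. Then $M\star X$ is simple if and only if $\dd(M,X)=0$, and in this case $\mathbf r_{M,X}$ is an isomorphism.
\item Let $M$ be real. The head and the socle of $M\star X$ are simple, each occurs once, and each determines $X$. A simple factor $Y$ has $\Lambda(M,Y)\le\Lambda(M,X)$, with equality exactly for the head. It has $\Lambda(Y,M)\le\Lambda(X,M)$, with equality exactly for the socle.
\item Let $M_1,M_2,M_3$ be any modules. If submodules $Z\subset M_1\star M_2$ and $Z'\subset M_2\star M_3$ satisfy $Z\star M_3\subset M_1\star Z'$, then some $M'\subset M_2$ satisfies $Z\subset M_1\star M'$ and $M'\star M_3\subset Z'$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{divide}
Let $M$ be real and $Y$ simple. If $\chi_M$ divides $\chi_Y$, then $Y\cong M\star X$ for a simple module $X$.
\end{lemma}

\begin{proof}
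Write $\chi_Y=\chi_M\sum c_X\chi_X$. Among the modules with $c_X\neq0$, let $X$ maximize $\Lambda(M,X)$ and let $X'$ maximize $\Lambda(X',M)$. By Theorem \ref{KKKO} 4), neither the head of $M\star X$ nor the socle of $M\star X'$ cancels, so both are $Y$. Hence $\Lambda(Y,M)=\Lambda(X',M)\ge\Lambda(X,M)$, and $Y$ is also the socle of $M\star X$. Since $Y$ occurs once, $M\star X=Y$.
\end{proof}

\begin{lemma}\label{sub}
Let $D$ be real, and let $M$ be a module such that $\mathbf r:=\mathbf r_{D,M}$ is an isomorphism. Then $M'\mapsto D\star M'$ is a bijection from the submodules of $M$ to those of $D\star M$.
\end{lemma}

\begin{proof}
Injectivity follows from exactness. Let $Z\subset D\star M$. Since $\mathbf r_{D,D}$ is a scalar, $\mathbf r_{D,D\star M}$ is a multiple of $\mathrm{id}\star\mathbf r$. By naturality it maps $D\star Z$ into $Z\star D$. Comparing dimensions gives $D\star\mathbf r(Z)=Z\star D$. By Theorem \ref{KKKO} 5), some $M'$ has $Z\subset D\star M'$ and $M'\star D\subset\mathbf r(Z)$. Comparing dimensions again gives $Z=D\star M'$.
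\end{proof}

A deformation of $M$ that is free over $\kk[z]$ gives a class in $\Ext^1(M,M)$ by reduction modulo $z^2$.

\begin{lemma}\label{detect}
Let $\mathrm{char}\,\kk=0$. Let $X$ be a simple direct summand of a product $M=M_1\star\cdots\star M_r$ of simple modules, and assume $\gamma_J(X)=\sum_j\gamma_J(M_j)$. For $c\in\kk^r$, let $\xi(c)\in\Ext^1(X,X)$ be the $X$-component of the class of $(M_1)_{c_1z}\star\cdots\star(M_r)_{c_rz}$. Then $\xi$ is linear, and $\xi(c)=0$ implies $\sum_jc_j\gamma_J(M_j)=0$.
\end{lemma}

\begin{proof}
Write the deformed action modulo $z^2$ as $y\mapsto y+z\delta(y)$. The cocycle $\delta$ is linear in $c$. Let $e$ be the sum of the idempotents of words having a $J$-tail of weight $\gamma:=\gamma_J(X)$. Let $y_i$ be the sum of the $\kappa_a$ over the letters $i$ in that tail. It is central in $R_\gamma$.

We trivialize the deformation of $eM$ by means of (\ref{top}). Then $\delta(y_i)$ acts on $eM$ by a scalar, namely the $\alpha_i$-coefficient of $\sum c_j\gamma_J(M_j)$. If $\xi(c)=0$, then the $X$-block of $\delta(y_i)$ is a commutator, so it has trace zero. Since $eX\ne0$, the scalar vanishes.
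\end{proof}

\section{Four subspaces and the modules $H_k$}

We write a $2N\times4N$ matrix as $(A_1\,A_2\,A_3\,A_4)$, where each block has $N$ columns, and we put $[ab]:=\det(A_a\,A_b)$. Let $\bA(m_1,\dots,m_4)$ be the space of polynomial functions that are invariant under $\mathrm{SL}_{2N}$ on the left and transform by $\prod_a\det^{m_a}$ under $\GL_N^4$ on the right. We only use even $\sum m_a$. Put $\bA_m:=\bA(m,m,m,m)$ and $\bA:=\bigoplus_m\bA_m$.

The $\GL_{2N}\times\GL_N^4$-translates of the matrices
\begin{equation}\label{slice}
\begin{pmatrix}1&1+Z&1&0\\0&1&1&1\end{pmatrix},\qquad Z\in\mathrm{Mat}_N(\CC),
\end{equation}
form the open set $[12][13][14][34]\ne0$. On (\ref{slice}) these four minors equal $1$, while $[23]=\det Z$ and $[24]=\det(1+Z)$. The restriction of $f\in\bA(m_1,\dots,m_4)$ to (\ref{slice}) is invariant under conjugation of $Z$. It is therefore a symmetric polynomial $\varphi_f$ in the eigenvalues $x_1,\dots,x_N$, and $\varphi_f$ determines $f$.

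\begin{lemma}\label{inv}
There are $h_0,\dots,h_N\in\bA_1$ with $\varphi_{h_k}=e_k$, and $\bA$ is the polynomial ring on them. We have
\[
[12][34]=h_0,\qquad[14][23]=h_N,\qquad[13][24]=h_0+\cdots+h_N.
\]
Moreover $[13]\bA_m=\bA(m+1,m,m+1,m)$, and similarly for the other five minors.
\end{lemma}

\begin{proof}
For diagonal $Z$, each $x_a$ occurs in just one column of $A_2$. So $\varphi_f$ has degree at most $m_2$ in each variable. Permuting the blocks, we find $\dim\bA(m_1,\dots,m_4)\le\binom{\min m_a+N}{N}$.

The coefficients in $s$ of
\[
\det\begin{pmatrix}A_1&A_2&A_3&0\\0&sA_2&A_3&A_4\end{pmatrix}
\]
lie in $\bA_1$, and this determinant restricts to $\det(1-s(1+Z))$. This gives the $h_k$. Their monomials of degree $m$ are linearly independent, and there are $\binom{m+N}N$ of them. The assertions follow from the dimension bound and from the values on (\ref{slice}).
\end{proof}

We give $h_k$ the \emph{level} $k$, so that the level of a homogeneous $f$ is the degree of $\varphi_f$. We regard the above functions as elements of $\CC[U]$ by taking the top $2N$ rows. Then $[12]=1$. Let $\beta$ be the weight of $[34]$. It has height $4N^2$, and $\bA_m$ has weight $m\beta$. Put
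\[
J_1:=\{1,\dots,2N-1\},\qquad J_2:=\{N+1,\dots,3N-1\}.
\]

\begin{lemma}\label{deg}
Let $0\neq f\in\bA_m$.
\begin{enumerate}
\item $d_{J_1,i}(f)$ is the degree in $s$ of $f$ along $Z+sY$, for generic $Z$ and generic $Y$ of rank $\min(i,2N-i)$. In particular, $d_{J_1,N}(f)=\deg\varphi_f$.
\item $d_{J_2,2N}(f)=mN-\mathrm{ord}_0\,\varphi_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma \ref{filt} 3). Unipotent column operations inside a block do not change $f$. For $J_1$, what remains is $A_2\mapsto A_2+sA_1Y$, where $Y$ is supported on $i$ rows (if $i\le N$) or on $2N-i$ columns (if $i\ge N$). By semi-invariance we may allow all $Y$ of the same rank, and we may compute on (\ref{slice}). There the operation is $Z\mapsto Z+sY$.

For 2), put $f'(A_1,A_2,A_3,A_4):=f(A_4,A_1,A_2,A_3)$, so that $d_{J_2,2N}(f)=d_{J_1,N}(f')$. Consider a direct sum of $N$ quadruples of vectors in planes. There $f$ equals $\prod_a([12]_a[34]_a)^m\varphi_f(x)$ up to a fixed sign, where $x_a=[14]_a[23]_a/([12]_a[34]_a)$. The rotation inverts each $x_a$. Hence $\varphi_{f'}(x)=\pm(x_1\cdots x_N)^m\varphi_f(x^{-1})$, which gives 2).
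\end{proof}

Over any field, the minors $[ab]$ are characters of real simple modules \cite[\S4]{KKOP}. Let $P$ and $Q$ be those of $[13]$ and $[24]$. Let $\mathcal S_m$ be the set of simple modules with character in $\bA_m$, and let $\mathcal S:=\bigcup_m\mathcal S_m$.

\begin{proposition}\label{H}
Over any field, we have:
\begin{enumerate}
\item Each $\bA(m_1,\dots,m_4)$ is spanned by simple characters, and the character of each $X\in\mathcal S$ is homogeneous for the level.
\item $\mathcal S_1=\{H_0,\dots,H_N\}$ with $\chi_{H_k}=h_k$. Each $H_k$ occurs once in $P\star Q$.
\item For $X,X'\in\mathcal S$, the modules $P\star X$, $Q\star X$ and $H_0\star X$ are simple, and $\dd(X,X')=0$. Moreover $\Lambda(H_j,H_k)=0$ for all $j,k$.
\item There is an integer $c$ such that $[P][H_k]=t^{c-2k}[H_k][P]$ in the graded Grothendieck ring for all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
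Put $r:=\frac12\sum m_a$. By the Borel--Weil theorem, $\bA(m_1,\dots,m_4)$ consists of the functions of the appropriate weight whose words satisfy two conditions. They begin with at most $r\delta_{i,2N}$ letters $i$, and they end in $N$, $2N$ or $3N$. This space is spanned by simple characters by Lemma \ref{filt} 2). By Lemma \ref{deg}, so are the subspaces of $\bA_m$ of level $\le l$ and of level $\ge l$. So is their intersection, which proves 1).

By 1), there is a simple module $H_k$ with character $c_kh_k$ for some $c_k\neq0$. Its multiplicity in $P\star Q$ is $1/c_k$. The matrix (\ref{slice}) with $Z=\mathrm{diag}(1^k,0^{N-k})$ gives a point of $U(\ZZ)$ at which $h_k=1$. Hence $c_k\in\ZZ$, so $c_k=1$. This proves 2).

By Lemmas \ref{inv} and \ref{divide}, every simple module with character in $[13]\bA_m$ has the form $P\star X$ with $X\in\mathcal S_m$. There are $\dim\bA_m$ such modules, so every $X\in\mathcal S_m$ arises. The same holds for $Q$. Each $X'\in\mathcal S_m$ is a factor of $(P\star Q)^{\star m}$, since the monomials in the $h_k$ span $\bA_m$. Theorem \ref{KKKO} 1) and 3) now give $\dd(X,X')=0$. As $H_0$ is the real module of $[34]$, the module $H_0\star X$ is simple. Next, we have
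\[
\Lambda(H_j,H_k)\le\Lambda(H_j,P)+\Lambda(H_j,Q),\qquad\Lambda(H_k,H_j)\le\Lambda(P,H_j)+\Lambda(Q,H_j).
\]
The two left-hand sides add up to zero, and so do the two right-hand sides. So both are equalities, and $\Lambda(H_j,H_k)$ is independent of $k$. It equals $\Lambda(H_j,H_j)=\dd(H_j,H_j)=0$. This proves 3).

By 3), we have $[P][H_k]=t^{a}[H_k][P]$ for some $a$. The weight $\pi$ of $P$ is supported in $J_2$, and $(\pi,\alpha_j)=2\delta_{j,2N}$ for $j\in J_2$. The class $[P]$ is the $N\times N$ corner quantum minor of the Levi subgroup $\GL_{2N}$ attached to $J_2$. It is central in the corresponding quantum group $U_t(\mathfrak n_{J_2})$ \cite{Ca}. Applying (\ref{top}) with $J=J_2$ to both products gives $a=-(\pi,\beta-\gamma_{J_2}(H_k))$. By Lemma \ref{deg} 2), this is $-(\pi,\beta)+2(N-k)$.
\end{proof}

\section{Exterior powers}

Let $E=H_1$ and $\mathcal C$ be as in the introduction. The simple objects of $\mathcal C_m$ lie in $\mathcal S_m$ and have level $m$. Hence $M\mapsto\varphi_{\chi_M}$ embeds the Grothendieck ring of $\mathcal C$ into the ring of symmetric polynomials.

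The part of $\bA_2$ of level two is spanned by $h_1^2$ and $h_0h_2$. So $E\star E$ has exactly one simple factor $X_{(2)}$ other than $H_0\star H_2$. At the integral point $Z=\mathrm{diag}(1,0,\dots,0)$ we have $h_1^2=1$ and $h_0h_2=0$. Therefore $X_{(2)}$ occurs once.

\begin{proposition}\label{sym}
The $R$-matrices make $\mathcal C$ a symmetric monoidal category. The symmetry $\sigma$ of $E\star E$ is defined over $\ZZ$. In characteristic zero, it acts by $1$ on $X_{(2)}$.
\end{proposition}

\begin{proof}
Choose a graded lattice $E_\ZZ$ in $E_{\mathbb Q}$. Its reduction has character $h_1$, so it is $E$ over every field. Write $\mathsf R_{E,E}(z)=z^s\sigma+O(z^{s+1})$ over $\ZZ$, with $\sigma\neq0$.

Since $\Lambda(E,E)=0$, the map $\mathsf R(-z)\mathsf R(z)$ has degree $4s$. On generators it is therefore a product of $2s$ factors $\pm(z+\kappa_a-\kappa_b)$. Its coefficient of $z^{2s}$ gives $\sigma^2=\pm1$. Over $\mathbb Q$, the map $\sigma$ acts on $X_{(2)}$ by a rational number. Hence $\sigma^2=1$, and after a change of sign we may assume that this number is $1$.

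Now work over $\kk$, and let $M\in\mathcal C_m$ and $M'\in\mathcal C_l$. By the hexagon identities and naturality, $\mathsf R_{M,M'}(z)$ is divisible by $z^{sml}$. Let $c_{M,M'}$ be the coefficient of $z^{sml}$, multiplied by the $ml$-th power of the sign just chosen. These maps are natural and satisfy the hexagon identities. The identity $c_{M',M}c_{M,M'}=1$ holds for powers of $E$, and it passes to sums and subquotients.
\end{proof}

Thus $\mathfrak S_j$ acts on $E^{\star j}$. We define $\wedge^jE$ as the image of the antisymmetrizer. For $1\le j\le N$, let $Y_j:=H_0^{\star(j-1)}\star H_j$. It is simple by Proposition \ref{H} 3).

\begin{lemma}\label{wedge}
Over any field, $\wedge^jE=0$ for $j>N$. For $1\le j\le N$, every simple factor of $\wedge^jE$ is $Y_j$.
\end{lemma}

\begin{proof}
The module $\wedge^jE$ over $\kk$ is a quotient of the reduction of the lattice $\wedge^jE_\ZZ$. So we may assume $\kk=\CC$. We show by induction that $h_0^{j-1}$ divides $\chi_{\wedge^jE}$. For $j=2$, this is Proposition \ref{sym}.

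By Pieri's rule, $E\star\wedge^{j+1}E$ is a direct summand of $\wedge^2E\star\wedge^jE$. The character of the latter lies in $h_0^j\bA$. This ideal is spanned by simple characters, by Proposition \ref{H} 3). Hence $h_0^j$ divides $h_1\chi_{\wedge^{j+1}E}$, and the induction proceeds.

So $\chi_{\wedge^jE}$ lies in $h_0^{j-1}\bA_1$ and has level $j$. It is therefore a multiple of $h_0^{j-1}h_j$ if $j\le N$, and zero if $j>N$.
\end{proof}

The next proposition is the key point. It rules out the possibility that the $H_k$ behave like independent real modules.

\begin{proposition}\label{nonzero}
If $\kk=\CC$, then $\wedge^NE\ne0$.
\end{proposition}

\begin{proof}
Let $d\ge1$ be maximal with $\wedge^dE\neq0$. Suppose $d<N$, and consider the simple module $X:=H_0\star H_{d+1}$.

\begin{claim}\label{c1}
If $j+l=d+1$ and $j,l\ge1$, then $X$ is not a factor of $H_j\star H_l$.
\end{claim}

\begin{proof}
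Otherwise $Y_{d+1}$ is a factor of $Y_j\star Y_l$, and hence of $M:=E^{\star(d+1)}$, by Lemma \ref{wedge}. The series $\lambda_u(M):=\sum_i\chi_{\wedge^iM}u^i$ is multiplicative in short exact sequences. Each $\wedge^iM$ is a sum of Schur functors of $E$, and those with more than $d$ rows vanish. By the Jacobi--Trudi formula and Lemma \ref{wedge}, $\lambda_u(M)$ is a polynomial in $u,h_0,\dots,h_d$. The series $\lambda_u$ of the simple factors of $M$ are then polynomials as well. So $\lambda_u(Y_{d+1})=1+h_0^dh_{d+1}u+\cdots$ divides $\lambda_u(M)$ in $\bA[u]$. This is impossible, since $\lambda_u(M)$ does not involve $h_{d+1}$.
\end{proof}

\begin{claim}\label{c2}
As a graded module, $P\star P\star Q\star Q$ contains $X$ exactly twice, with shifts that differ by $2(d+1)\ge4$.
\end{claim}

\begin{proof}
Write $[P][Q]=\sum_kt^{a_k}[H_k]$. Proposition \ref{H} 4) gives
\[
[P]^2[Q]^2=\sum_jt^{a_j}[P][H_j][Q]=\sum_{j,l}t^{a_j+a_l+c-2j}[H_j][H_l].
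\]
By the level and Claim \ref{c1}, only $(j,l)=(0,d+1)$ and $(d+1,0)$ contribute to $X$. We have $[H_0][H_{d+1}]=[H_{d+1}][H_0]$, since $\Lambda(H_0,H_{d+1})=0$. The claim follows.
\end{proof}

We continue the proof of Proposition \ref{nonzero} by studying the graded family
\[
\mathbf M:=P_z\star P_{-z}\star Q_z\star Q_{-z}
\]
over $\CC[z]$. The families $P_z\star P_{-z}$ and $P_{-z}\star P_z$ have opposite classes in $\Ext^1(P\star P,P\star P)$. Since $P$ is real, the normalized $R$-matrix is an isomorphism between them that reduces to the identity at $z=0$. So both classes vanish. The same holds for $Q$. Hence $\mathbf M/z^2\mathbf M$ is a trivial graded deformation.

Let $e\in R_{2\beta}$ be a primitive idempotent of degree zero with $eX\neq0$, and let $y\in eR_{2\beta}e$ have degree two. By Claim \ref{c2}, the $\CC[z]$-module $e\mathbf M$ has a homogeneous basis $v_1,v_2$ with $\deg v_2-\deg v_1\ge4$. We choose it so that the matrix of $y$ is constant modulo $z^2$. The diagonal entries of this matrix lie in $\CC z$ by degree, so they vanish. The coefficient of $v_2$ in $yv_1$ has negative degree, so it vanishes too. Thus $y$ is nilpotent on $e\mathbf M$.

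After inverting $z$, the $R$-matrix identifies $\mathbf M$ with $(P\star Q)_z\star(P\star Q)_{-z}$. The latter has the subquotient
\[
\mathbf X:=(H_0)_z\star(H_{d+1})_{-z}.
\]
Here $e\mathbf X$ is free of rank one, with a homogeneous generator $v$. So every $y$ as above acts on it by zero. It follows that $\CC v$ is stable under $eR_{2\beta}e$ in $e\mathbf X/z^2e\mathbf X$. Hence $R_{2\beta}v$ is a complement to $z\mathbf X/z^2\mathbf X$, and the class of $\mathbf X$ in $\Ext^1(X,X)$ is zero.

Lemma \ref{detect} now gives $\gamma_{J_1}(H_0)=\gamma_{J_1}(H_{d+1})$. But their $\alpha_N$-coefficients are $0$ and $d+1$, by Lemma \ref{deg} 1). This contradiction proves the proposition.
\end{proof}

\section{Identification with representations of $\GL_N$}

Let $\mathsf{Tilt}^+_d$ be the category of polynomial tilting modules of $\GL_d$. It consists of the direct summands of sums of tensor products of exterior powers of $\kk^d$.

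\begin{lemma}\label{tilt}
If $\wedge^{d+1}E=0$, then there is a symmetric monoidal functor $\mathsf{Tilt}^+_d\to\mathcal C$ that sends $\wedge^j\kk^d$ to $\wedge^jE$.
\end{lemma}

\begin{proof}
For a composition $\mathbf a$ of $m$, let $\mathfrak a_{\mathbf a}\in\kk\mathfrak S_m$ be the antisymmetrizer of its Young subgroup. Let $\mathcal W$ be the symmetric monoidal category whose objects are the compositions, and whose morphisms are the homomorphisms between the right ideals $\mathfrak a_{\mathbf a}\kk\mathfrak S_m$. A group algebra is self-injective, so each such homomorphism is left multiplication by an element of $\kk\mathfrak S_m$. Therefore $\mathbf a\mapsto\mathfrak a_{\mathbf a}E^{\star m}=\wedge^{a_1}E\star\wedge^{a_2}E\star\cdots$ is a symmetric monoidal functor $\mathcal W\to\mathcal C$.

The same construction applies to $\kk^d$. It identifies $\mathsf{Tilt}^+_d$ with the additive Karoubi envelope of the quotient of $\mathcal W$ by the objects having a part greater than $d$. This is Donkin's theorem, in the form of \cite[Theorem 4.14]{BEEO}. Our functor kills those objects, so it descends.
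\end{proof}

\begin{lemma}\label{subgroup}
Let $N\ge3$, and let $G\subset\GL_N$ be a closed subgroup scheme. If restriction $K(\mathrm{Rep}\,\GL_N)_{\mathbb Q}\to K(\mathrm{Rep}\,G)_{\mathbb Q}$ is bijective, then $G=\GL_N$.
\end{lemma}

\begin{proof}
In characteristic zero, put $H:=G$. In characteristic $p$, let $H\subset\GL_N$ be the image of $G$ under a power of the Frobenius map large enough for $H$ to be reduced. Inflation from $H$ to $G$ is injective on Grothendieck groups. Restriction from $\GL_N$ to $H$ is injective as well, since Frobenius twisting is injective on characters.

Let $T$ be a maximal torus of $\GL_N$ that contains a maximal torus $T'$ of $H$. Suppose a non-trivial character $\mu$ of $T$ is trivial on $T'$, and put $a:=|H/H^\circ|$. The $a$-th power of each semisimple element of $H$ is conjugate into $T'$. So the non-zero virtual character $\prod_{w\in\mathfrak S_N}(1-e^{aw\mu})$ is a difference of two representations that have the same characteristic polynomials on $H$. By the Brauer--Nesbitt theorem it restricts to zero, a contradiction. Thus $H$, and hence $G$, has rank $N$. After conjugating $G$, we may assume that both contain the diagonal torus $T$.

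By hypothesis, the $T$-characters of $G$-modules are $\mathfrak S_N$-invariant, and those of the simple modules are linearly independent. The same then holds for $H$. In particular, $\mathrm{Lie}\,H$ is either $\mathrm{Lie}\,T$ or $\mathfrak{gl}_N$. In the second case, $\dim G=N^2$ and we are done.

In the first case, $\Gamma:=H/T$ is a subgroup of $\mathfrak S_N$. The root spaces in a $\Gamma$-orbit span an $H$-module, so $\Gamma$ is transitive on the $N(N-1)$ roots. Simple $\kk\Gamma$-modules have constant $T$-characters, so there is only one of them. Hence $\Gamma$ is trivial or a $p$-group. This is impossible, because $N(N-1)$ is not a prime power.
\end{proof}

\begin{theorem}\label{main}
There is a symmetric monoidal equivalence $\mathsf F$ from the category of polynomial representations of $\GL_N$ to $\mathcal C$, with $\mathsf F(\wedge^j\kk^N)=Y_j$ for $1\le j\le N$. If $W$ has degree $m$, then $\chi_{\mathsf F(W)}$ is the element $f\in\bA_m$ with $\varphi_f=\mathrm{ch}\,W$.
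\end{theorem}

\begin{proof}
We prove the theorem first in characteristic zero, and then repeat the argument in characteristic $p$. Only the first claim treats the two cases differently.

\begin{claim}\label{c3}
The module $D:=\wedge^NE$ is real and simple, and $c_{D,D}=\mathrm{id}$.
\end{claim}

\begin{proof}
Let $d\le N$ be maximal with $D:=\wedge^dE\ne0$. The symmetry of $\det\otimes\det$ is the identity for $\GL_d$, so $c_{D,D}=\mathrm{id}$ by Lemma \ref{tilt}. For a submodule $D'\subset D$, naturality gives $D'\star D=D\star D'$ inside $D\star D$. Hence $D'\star(D/D')=0$, and $D$ is simple. So $D=Y_d$, and it is real by Theorem \ref{KKKO} 2).

In characteristic zero, $d=N$ by Proposition \ref{nonzero}. In characteristic $p$, suppose $d<N$. By the theorem in characteristic zero, $Y_d\star Y_d$ is reducible over $\CC$, because $\wedge^d\CC^N\otimes\wedge^d\CC^N$ is. The character of $Y_d$ is independent of the field. So $Y_d\star Y_d$ is reducible over $\kk$, a contradiction.
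\end{proof}

By Lemma \ref{sub}, the exact functor $D\star-$ on $\mathcal C$ induces bijections on submodules. Applying this to graphs of morphisms, we see that it is fully faithful.

Let $\mathcal D$ be the category obtained from $\mathcal C$ by inverting $D$ (see \cite[Appendix A]{KKK}). It is the union of the copies $\mathcal C\star D^{-a}$ of $\mathcal C$, and each copy is full and closed under subquotients. It is abelian, and it is symmetric monoidal because $c_{D,D}=\mathrm{id}$. Its product is exact, and a product of non-zero objects is non-zero.

Lemma \ref{tilt} gives a symmetric monoidal functor $\mathsf F$ from all tilting modules of $\GL_N$ to $\mathcal D$. By Lemma \ref{wedge}, it acts on Grothendieck rings by $e_j\mapsto m_je_j$ for some positive integers $m_j$. Therefore
\begin{equation}\label{K}
K(\mathrm{Rep}\,\GL_N)_{\mathbb Q}\ \cong\ K(\mathcal D)_{\mathbb Q}=\mathbb Q[e_1,\dots,e_{N-1},e_N^{\pm1}].
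\end{equation}
In particular, $\mathsf F$ kills no non-zero tilting module.

\begin{claim}\label{c4}
$\mathsf F$ extends to an exact symmetric monoidal functor $\mathrm{Rep}\,\GL_N\to\mathcal D$.
\end{claim}

\begin{proof}
In characteristic zero, every module is tilting. In characteristic $p$, the bounded homotopy category of tilting modules is equivalent to $D^b(\mathrm{Rep}\,\GL_N)$. So $\mathsf F$ extends to a symmetric monoidal triangulated functor into $D^b(\mathcal D)$.

Let $W$ be a module, and let $\mathrm{St}$ be a Steinberg module of sufficiently large highest weight. By Kempf's theorem and the tensor identity, $W\otimes\mathrm{St}$ and its dual have good filtrations. So $W\otimes\mathrm{St}$ is tilting, and the complex $\mathsf F(W)\star\mathsf F(\mathrm{St})$ has cohomology only in degree zero. Since $\mathsf F(\mathrm{St})\neq0$, the same is true of $\mathsf F(W)$. Taking $H^0$ gives the required functor.
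\end{proof}

\begin{claim}[cf.\ \cite{Be} Proposition 1]\label{c5}
There is a closed subgroup scheme $G\subset\GL_N$ with $\mathcal D\cong\mathrm{Rep}\,G$, such that $\mathsf F$ is the restriction functor.
\end{claim}

\begin{proof}
Consider the commutative algebra $\mathcal O:=\mathsf F(\kk[\GL_N])$ in $\mathrm{Ind}\,\mathcal D$. There are isomorphisms of $\mathcal O$-modules $\mathcal O\star\mathsf F(W)\cong\mathcal O\otimes_\kk W$, natural and monoidal in $W$. Let $B$ be the quotient of $\mathcal O$ by a maximal ideal. It is a simple $B$-module. The field $\mathrm{End}_B(B)=\Hom(\mathbf 1,B)$ has countable dimension over $\kk$, so it equals $\kk$.

Every $M\in\mathcal D$ is a subquotient of some $\mathsf F(W)$. Hence $B\star M$ is a free $B$-module of finite rank. It follows that $\omega(M):=\Hom(\mathbf 1,B\star M)$ is an exact faithful symmetric monoidal functor to vector spaces, and that $\omega\mathsf F$ is the forgetful functor.

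By Tannakian reconstruction \cite[\S2]{DM}, $\mathcal D$ is the category of representations of an affine monoid scheme $G$ mapping to $\GL_N$. The subquotient property makes this map a closed immersion. Finally, a closed submonoid scheme of an algebraic group is a subgroup scheme. Indeed, for a point $g$ over a Noetherian base, the chain $G\supset gG\supset g^2G\supset\cdots$ stabilizes, so $gG=G$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. By (\ref{K}) and Lemma \ref{subgroup}, we have $G=\GL_N$. So $\mathsf F$ is an equivalence. Then $\wedge^jE$ is simple, so $m_j=1$, and this gives the character formula. The Schur algebra $S(N,m)$ acts faithfully on $(\kk^N)^{\otimes m}$. So the polynomial representations of degree $m$ are exactly the subquotients of sums of copies of this module, and they correspond to $\mathcal C_m$.
\end{proof}

The category $\mathcal C_m$ is the module category of the image of $R_{m\beta}$ in $\mathrm{End}_\kk(E^{\star m})$. This completes the proof of Theorem \ref{A}.

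\begin{corollary}\label{dec}
Let $\lambda$ be a partition of $m$ with at most $N$ parts. In any characteristic, we have
\[
\chi_{\mathsf L_\CC(\lambda)}=\sum_\mu[\Delta(\lambda):L(\mu)]\ \chi_{\mathsf L_\kk(\mu)}.
\]
In particular, the decomposition matrices of $S(N,m)$ and, for $m\le N$, of $\mathfrak S_m$ are submatrices of that of $R_{m\beta}$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, both sides are the element $f\in\bA_m$ with $\varphi_f=s_\lambda$. Modular reduction preserves characters, and simple characters are linearly independent. For $m\le N$, the decomposition matrix of $\mathfrak S_m$ is a submatrix of that of $S(N,m)$ \cite[\S6.6]{Gr}.
\end{proof}

The Schur algebras of rank less than three are covered too, since their decomposition matrices are submatrices of those of rank three \cite[\S6.6]{Gr}. The module $\Delta(p)$ of $\GL_3$ is reducible in characteristic $p$, so every prime gives a non-trivial decomposition number in type $\mathsf A_{11}$.

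\section{Self-extensions of prime modules}

In this section $\kk$ has characteristic zero. Let $\rho:=(N-1,\dots,1,0)$.

\begin{theorem}\label{ext}
There is a simple module $X\in\mathcal S_{N-1}$ with $\varphi_{\chi_X}=s_\rho$. It is prime, and $\dim\Ext^1(X,X)\ge N-1$.
\end{theorem}

\begin{proof}
Put $M:=H_1\star\cdots\star H_{N-1}$ and $a:=\binom{N-1}2$. By Proposition \ref{H} 3) and Theorem \ref{main}, we have
\[
H_0^{\star a}\star M\cong Y_1\star\cdots\star Y_{N-1}\cong\mathsf F(\wedge^1\kk^N\otimes\cdots\otimes\wedge^{N-1}\kk^N).
\]
This module is semisimple and contains $\mathsf L_\kk(\rho)$. The map $\mathbf r_{H_0^{\star a},M}$ is a composite of isomorphisms. By Lemma \ref{sub}, $M$ is semisimple. It therefore has a simple direct summand $X$ with $\varphi_{\chi_X}=s_\rho$.

Let $i\in J_1$ and $i':=\min(i,2N-i)$. By Lemma \ref{deg} 1), the $\alpha_i$-coefficient of $\gamma_{J_1}(H_k)$ is $\min(i',k)$. Taking $Z$ and $Y$ diagonal shows that the $\alpha_i$-coefficient of $\gamma_{J_1}(X)$ is at least $\rho_1+\cdots+\rho_{i'}=\sum_{k=1}^{N-1}\min(i',k)$. The reverse inequality holds because $X\subset M$. Hence $\gamma_{J_1}(X)=\sum_k\gamma_{J_1}(H_k)$.

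The matrix $(\min(i,k))_{1\le i,k\le N-1}$ is invertible, so the weights $\gamma_{J_1}(H_k)$ are linearly independent. By Lemma \ref{detect}, the map $\xi:\kk^{N-1}\to\Ext^1(X,X)$ is injective.

It remains to see that $X$ is prime. We show that $f:=\chi_X$ is irreducible, first as a polynomial on $2N\times4N$ matrices. Each irreducible factor of $f$ lies in some $\bA(m_1,\dots,m_4)$, because $\GL_{2N}\times\GL_N^4$ is connected. The polynomial $s_\rho=\prod_{a<b}(x_a+x_b)$ is irreducible in the ring of symmetric polynomials. So all factors but one are constant on (\ref{slice}). Such a factor has no zero on the open set $[12][13][14][34]\neq0$, so it is a multiple of one of these four minors.

Suppose one of them divides $f$. By Lemma \ref{inv}, one of $h_0$, $h_N$ and $\sum_kh_k$ then divides $f$ in $\bA$. In the first case $s_\rho$ would have degree less than $N-1$ in $x_1$. In the other two cases it would vanish on $x_1=0$ or on $x_1=-1$. None of these holds, so $f$ is irreducible.

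The open set $[12]\neq0$ is the product of $\GL_{2N}$ with the affine space of matrices satisfying $(A_1\,A_2)=1$. So $f$ restricts to an irreducible function on that affine space. The group $U$ is a trivial affine space bundle over it, so $f$ is irreducible in $\CC[U]$. A factorization of $X$ would give a factorization of $f$, and hence $X$ is prime.
\end{proof}

\begin{corollary}\label{CMY}
For $N\ge3$ and $q$ generic, $U_q(\widehat{\mathfrak{sl}}_{4N})$ has a finite-dimensional prime simple module whose space of self-extensions has dimension at least $N-1$.
\end{corollary}

\begin{proof}
By \cite{Fu}, the quantum affine Schur--Weyl functor of type $\mathsf A_{4N-1}$ is a monoidal equivalence from our module category onto a Serre subcategory of the finite-dimensional $U_q(\widehat{\mathfrak{sl}}_{4N})$-modules. The simple objects of this subcategory are those whose highest monomials involve only a prescribed set of variables. The functor therefore preserves $\Ext^1$.

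Suppose the image of $X$ is a tensor product of two modules. Both factors are simple, and their highest monomials multiply to that of the image of $X$. So both lie in the subcategory, and one of them is trivial by Theorem \ref{ext}.
\end{proof}

\begin{thebibliography}{KKKO2}
\small
\bibitem[Be]{Be} R.~Bezrukavnikov, On tensor categories attached to cells in affine Weyl groups, Adv. Stud. Pure Math. 40 (2004).
\bibitem[BEEO]{BEEO} J.~Brundan, I.~Entova-Aizenbud, P.~Etingof, V.~Ostrik, Semisimplification of the category of tilting modules for $GL_n$, Adv. Math. 375 (2020).
\bibitem[BKM]{BKM} J.~Brundan, A.~Kleshchev, P.~McNamara, Homological properties of finite-type Khovanov--Lauda--Rouquier algebras, Duke Math. J. 163 (2014).
\bibitem[Ca]{Ca} P.~Caldero, Sur le centre de $U_q(\mathfrak n^+)$, Beitr\"age Algebra Geom. 35 (1994).
\bibitem[CEH]{CEH} K.~Coulembier, I.~Entova-Aizenbud, T.~Heidersdorf, Monoidal abelian envelopes and a conjecture of Benson and Etingof, Algebra Number Theory 16 (2022).
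\bibitem[CMY]{CMY} V.~Chari, A.~Moura, C.~Young, Prime representations from a homological perspective, Math. Z. 274 (2013).
\bibitem[DM]{DM} P.~Deligne, J.~Milne, Tannakian categories, Lecture Notes in Math. 900 (1982).
\bibitem[Dr]{Dr} J.~Droschl, Socle formulas and pole orders in type A via vanishing cycles, arXiv:2612.02107.
\bibitem[Fu]{Fu} R.~Fujita, Affine highest weight categories and quantum affine Schur--Weyl duality of Dynkin quiver types, Represent. Theory 26 (2022).
\bibitem[Gr]{Gr} J.~A.~Green, Polynomial representations of $GL_n$, Lecture Notes in Math. 830 (1980).
\bibitem[Kat]{Kat} S.~Kato, Poincar\'e--Birkhoff--Witt bases and Khovanov--Lauda--Rouquier algebras, Duke Math. J. 163 (2014), 619--663.
\bibitem[KKK]{KKK} S.-J.~Kang, M.~Kashiwara, M.~Kim, Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras, Invent. Math. 211 (2018).
\bibitem[KKKO1]{KKKO1} S.-J.~Kang, M.~Kashiwara, M.~Kim, S.-j.~Oh, Simplicity of heads and socles of tensor products, Compos. Math. 151 (2015).
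\bibitem[KKKO2]{KKKO2} S.-J.~Kang, M.~Kashiwara, M.~Kim, S.-j.~Oh, Monoidal categorification of cluster algebras, J. Amer. Math. Soc. 31 (2018).
\bibitem[KKOP]{KKOP} M.~Kashiwara, M.~Kim, S.-j.~Oh, E.~Park, Monoidal categories associated with strata of flag manifolds, Adv. Math. 328 (2018).
\bibitem[KL]{KL} M.~Khovanov, A.~Lauda, A diagrammatic approach to categorification of quantum groups I, Represent. Theory 13 (2009).
\bibitem[KM]{KM} A.~Kleshchev, R.~Muth, Imaginary Schur--Weyl duality, Mem. Amer. Math. Soc. 245 (2017).
\bibitem[KR]{KR} A.~Kleshchev, A.~Ram, Representations of Khovanov--Lauda--Rouquier algebras and combinatorics of Lyndon words, Math. Ann. 349 (2011).
\bibitem[Le]{Le} B.~Leclerc, Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$, Transform. Groups 8 (2003).
\bibitem[LM]{LM} E.~Lapid, A.~M\'\i nguez, A binary operation on irreducible components of Lusztig's nilpotent varieties II, arXiv:2111.05162.
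\bibitem[Mc]{Mc} P.~McNamara, Non-perverse parity sheaves on the flag variety, preprint (2018).
\bibitem[R]{R} R.~Rouquier, 2-Kac--Moody algebras, arXiv:0812.5023.
\bibitem[RS]{RS} B.~Rhoades, M.~Skandera, Temperley--Lieb immanants, Ann. Comb. 9 (2005).
\bibitem[VV]{VV} M.~Varagnolo, E.~Vasserot, Canonical bases and KLR-algebras, J. reine angew. Math. 659 (2011).
\bibitem[Wi]{Wi} G.~Williamson, On an analogue of the James conjecture, Represent. Theory 18 (2014).
\end{thebibliography}

\end{document}
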